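\documentclass[12pt]{amsart}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsfonts}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\disk}{\mathbb{D}}
\newcommand{\sphere}{\bar{\mathbb{C}}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Met}{\mathcal{G}}
\newcommand{\Amp}{\mathcal{A}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bz}{\mathbf{z}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Conformal field theory on quasi-Fuchsian space]{Reflection positivity and the analytic continuation of conformal field theory to quasi-Fuchsian space}
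\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider reflection positive two-dimensional conformal field theories, with no assumption of rationality, of discrete spectrum, or even of continuity in the moduli. We prove that in every genus the correlation functions are real analytic on the Teichm\"uller space $T$, and that they extend holomorphically to the whole of $T\times\overline{T}$. This establishes the analytic factorization postulated by Friedan and Shenker.

We also prove that the amplitudes of bordered surfaces in a unitary Segal theory extend holomorphically to complex metrics, including the allowable metrics of Kontsevich and Segal, and that the conformal block expansion in any channel converges absolutely on all of $T\times\overline{T}$. Finally, Lorentzian correlation functions of any number of points are real analytic away from the light cones.
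\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that the left-moving and right-moving parts of a unitary conformal field theory can be placed on two unrelated Riemann surfaces. A correlation function, computed in the metric of constant curvature, is a function on the Teichm\"uller space $T$ of surfaces of genus $p$ with $n$ punctures. We prove that it is the restriction to the diagonal of a function
\[
 \bZ(X,Y), \qquad (X,Y)\in T\times T,
\]
which is holomorphic in $X$ and antiholomorphic in $Y$ (Theorem \ref{th:main}). By simultaneous uniformization \cite{Bers}, this is a holomorphic function on the entire quasi-Fuchsian space. The only hypotheses are conformal covariance and reflection positivity across a single circle. The proof combines an explicit formula on the sphere, the fact that positivity of a holomorphic kernel propagates, and a global version of Gardiner-Schiffer variation.

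The question goes back to Friedan and Shenker \cite{FS}. They proposed to describe a conformal field theory by its partition functions, and postulated that these arise by pairing a holomorphic and an antiholomorphic section of projectively flat bundles over moduli space. In Segal's formulation \cite{Segal} the underlying space is the rigged moduli space of surfaces with parametrized boundaries. Radnell and Schippers \cite{RS} identified it with a quotient of the Teichm\"uller space of a bordered surface, and Radnell, Schippers and Staubach \cite{RSS} gave a refinement of it the structure of a complex Hilbert manifold. Their purpose was to provide a setting for the holomorphicity statements of conformal field theory; see \cite{RSSsurvey}. For a chiral theory, holomorphic dependence on the surface is an axiom. The amplitudes of a full theory are not holomorphic, and its axioms do not mention the complex structure of the moduli space. It is thus natural to ask whether this complex structure governs every full theory, or only those which were assembled from chiral pieces in the first place. A closely related requirement, holomorphic dependence on a complex-valued metric, was later made the basis of a definition of quantum field theory by Kontsevich and Segal \cite{KS}.

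The continuation to $T\times\overline T$ has been available for theories whose holomorphic blocks are under control. For rational theories it follows from the theory of bundles of conformal blocks \cite{TUY,DGT,Gui}; see also \cite{CC} for holomorphic vertex operator algebras. For the free boson it amounts to the extension of the determinant of the Laplacian, due to Kim \cite{Kim}, and see also \cite{MT}. For Liouville theory with $c>25$ it follows from the recent global construction of Virasoro blocks by Baverez, Guillarmou, Kupiainen, Rhodes and Xie \cite{BGKRX}. For a general unitary theory, the cases known to us have a single modulus. On the torus one uses the $q$-expansion. The sphere with four points was treated by Maldacena, Simmons-Duffin and Zhiboedov \cite{MSZ}, who deduced that four-point functions have no Lorentzian singularities other than those on light cones. When a stress tensor is given, the holomorphic representations of the semigroup of annuli \cite{Neretin,HT} allow one to vary the left and right structures independently inside a fixed system of annuli.

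We treat all $(p,n)$ at once, and we assume neither a stress tensor nor any information about the spectrum. Besides Theorem \ref{th:main} we obtain the following.
\begin{enumerate}
\item Every reflection positive partition function has the form postulated by Friedan and Shenker, with bundles of possibly infinite rank (Corollary \ref{co:FS}).
\item The result of \cite{MSZ} holds for any number of points (Corollary \ref{co:Lorentz}).
\item In a unitary Segal theory the amplitudes of bordered surfaces extend to holomorphic Hilbert space valued functions of a complex metric, compatibly with sewing. The domain contains all metrics which are allowable in the sense of \cite{KS} and standard near the boundary and the insertions (Theorem \ref{th:bordered}).
\item The conformal block expansion in any channel converges absolutely on all of $T\times\overline T$. Thus the crossing equations hold there in every genus (Theorem \ref{th:waves}).
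\end{enumerate}
The axioms we use require equal left and right central charges and a finite partition function on the sphere. The second condition holds for theories with a normalizable vacuum, and it excludes Liouville theory. We make no claim about the growth of $\bZ$ at the boundary of quasi-Fuchsian space.

The paper is organized as follows. In Section \ref{se:axioms} we state the axioms, and continue the conformal anomaly to complex metrics. The anomaly determines the partition function of the sphere, and hence all inner products between states of a disc. In Section \ref{se:discs} we deduce that these states extend holomorphically to complex metrics on the disc. The lemma used there is a form of an argument of Glaser \cite{Glaser} from the Osterwalder-Schrader theory. In Section \ref{se:Teich} we show that any compact part of Teichm\"uller space can be swept out by varying the complex structure inside one sufficiently large disc. Section \ref{se:main} puts these facts together to prove the main theorem. Finally, in Section \ref{se:bordered} we apply the main theorem to doubles in order to treat bordered surfaces, and prove the convergence of the expansions.

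\section{Reflection positive theories and complex metrics}\label{se:axioms}

In Section \ref{se:definitions} we give the axioms, in the metric formulation of \cite{Gawedzki}. In Section \ref{se:complex_metrics} we define the space of complex metrics, and in Section \ref{se:anomaly} we extend the anomaly to this space.

\subsection{The axioms}\label{se:definitions}

All surfaces are smooth, compact and oriented. Fix $c\in\R$ and a set of labels, which stand for primary fields. Each label has real weights $h,\tilde h$ with $h-\tilde h\in\mathbb Z$, and the set of labels has an involution which preserves the weights. A surface is \emph{decorated} if finitely many distinct interior points are chosen, each with a label and a non-zero tangent vector. We also allow unlabelled points, which have weights zero and no effect on any of the functions below.

For a Riemannian metric $g$, let $\kappa_g$ be the Gauss curvature times the area form. If $g'=e^{2\sigma}g$, the Liouville action is
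\begin{equation}\label{eq:Liouville}
 L(g',g)=\frac1{24\pi}\int\sigma\,(\kappa_g+\kappa_{g'})
 =\frac1{24\pi}\int\left(|d\sigma|_g^2\,dA_g+2\sigma\kappa_g\right).
\end{equation}
If there is a boundary we require $\sigma$ to vanish near it. One has $L(g'',g)=L(g'',g')+L(g',g)$.

A decorated Riemannian surface $S$ is \emph{admissible} if each boundary curve is parametrized by $S^1$ and has a collar on which the metric is the flat product $d\theta^2+dt^2$. A boundary curve is outgoing if its parametrization agrees with the boundary orientation, and incoming otherwise. The \emph{mirror image} $\bar S$ is obtained by reversing the orientation and applying the involution to the labels. A \emph{cap} is a connected admissible surface with exactly one boundary curve, which is outgoing. Two caps $S,S'$ can be sewn to form a closed surface $S\cup\bar S'$.

\begin{definition}\label{de:RP}
A \emph{reflection positive theory} of central charge $c$ is a complex valued function $Z$ of closed connected decorated Riemannian surfaces with the following properties.
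\begin{enumerate}
\item $Z$ is invariant under isometries which preserve orientation and decoration.
\item If $g'=e^{2\sigma}g$, then $Z(\Sigma,g')=e^{cL(g',g)}Z(\Sigma,g)$.
\item Multiplying the tangent vector at a point with weights $h,\tilde h$ by $\lambda\in\C\setminus\{0\}$ multiplies $Z$ by $\lambda^h\bar\lambda^{\tilde h}$.
\item For any caps $S_1,\dots,S_k$, the matrix $\big(Z(S_i\cup\bar S_j)\big)$ is positive semidefinite.
\end{enumerate}
\end{definition}

No regularity of $Z$ is assumed. By (4) there are a Hilbert space $\Hil$ and vectors $\Psi(S)\in\Hil$, one for each cap, such that
\begin{equation}\label{eq:GNS}
 \langle\Psi(S),\Psi(S')\rangle=Z(S\cup\bar S').
\end{equation}
Our inner products are linear in the first variable.

\begin{definition}\label{de:Segal}
A \emph{unitary Segal theory} consists of a Hilbert space $\Hil$ and, for each connected admissible surface $S$ with $b_+$ outgoing and $b_-$ incoming curves, a vector
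\[
 \Amp(S)\in\Hil^{\otimes b_+}\otimes\overline{\Hil}^{\otimes b_-}
\]
in the Hilbert tensor product. These satisfy (1)--(3) above and $\Amp(\bar S)=\overline{\Amp(S)}$. Furthermore, sewing two surfaces along any collection of boundary curves corresponds to contraction of their amplitudes.
\end{definition}

The amplitudes of closed surfaces in a unitary Segal theory form a reflection positive theory, and we may take $\Psi=\Amp$ in \eqref{eq:GNS}. Definition \ref{de:Segal} is needed only in Section \ref{se:bordered}.

For a metric $g$ on a closed connected surface, let $g_{\rm can}$ be a conformally equivalent metric which is round of curvature one, flat of area one, or of curvature $-1$, according to the genus. Set
\[
 \Nor(g)=\exp L(g,g_{\rm can}),\qquad \widehat Z=\Nor^{-c}Z .
\]
On the sphere $\Nor$ does not depend on the choice of $g_{\rm can}$, because $m\mapsto L(m^*g_{\rm can},g_{\rm can})$ is a homomorphism from the simple group $\mathrm{PSL}(2,\C)$ to $\R$. The function $\widehat Z$ depends only on the decorated Riemann surface. In particular, on a sphere without decoration
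\begin{equation}\label{eq:sphere}
 Z(S^2,g)=\widehat Z(S^2)\,\Nor(g)^c,
\end{equation}
where $\widehat Z(S^2)$ is a constant.

\subsection{Complex metrics}\label{se:complex_metrics}

Let $S$ be an admissible surface, possibly closed, with metric $g_0$. Write $g_0=\rho|dz|^2$ in local conformal coordinates. Fix a closed set $U$ consisting of product collars of the boundary curves and small discs about the labelled points.

\begin{definition}
The space $\Met(S)$ of \emph{complex metrics} consists of the triples $g=(\sigma,\mu,\bar\nu)$, where $\sigma$ is a smooth complex valued function, $\mu$ and $\nu$ are smooth Beltrami differentials with $\|\mu\|_\infty,\|\nu\|_\infty<1$, and all three vanish on $U$. We associate to such a triple the symmetric tensor
\[
 g=e^{2\sigma}\rho\,(dz+\mu\,d\bar z)(d\bar z+\bar\nu\,dz).
\]
It is \emph{real} if $\sigma$ is real and $\mu=\nu$.
\end{definition}

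The real points are exactly the Riemannian metrics which agree with $g_0$ on $U$. A general point carries two complex structures $\mu$ and $\nu$, the left and the right one. The tensor determines the triple up to adding an integer multiple of $\pi i$ to $\sigma$ on each component of $S$. The curvature form $\kappa_g$ is given by a differential expression in $(\sigma,\mu,\bar\nu)$ whose denominators are powers of $1-\mu\bar\nu$. So $\kappa_g$ is defined for all complex metrics. The first formula in \eqref{eq:Liouville} then defines $L(g',g)$ for any two complex metrics with the same $\mu$ and $\nu$, using the difference of their first components.

With the coordinates $(\sigma,\mu,\bar\nu)$, the space $\Met(S)$ is a convex open subset of a complex Fr\'echet space. We call a map on $\Met(S)$ \emph{holomorphic} if it is continuous, and holomorphic on each finite-dimensional affine slice. Every point lies in a finite-dimensional slice $V\subset\C^m$ through the origin whose real points are $V\cap\R^m$. Hence we have the \emph{identity principle}: a holomorphic map which vanishes at all real metrics is zero.

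For $g\in\Met(S)$ let $\bar g\in\Met(\bar S)$ be the complex conjugate metric on the mirror image. In the coordinate $\bar z$ it is the triple $(\bar\sigma,\bar\mu,\nu)$, so $g\mapsto\bar g$ is antilinear.

\begin{remark}\label{re:allowable}
A complex symmetric tensor on a surface is allowable in the sense of \cite{KS} if at each point it has the form $\lambda_1y_1^2+\lambda_2y_2^2$ in some real basis, with $|\arg\lambda_1|+|\arg\lambda_2|<\pi$. Its two linear factors $y_1\pm i\sqrt{\lambda_2/\lambda_1}\,y_2$ define complex structures with opposite orientations. Its area element $\sqrt{\lambda_1\lambda_2}$ has positive real part, which fixes a branch of $\sigma$. Thus every allowable metric which agrees with $g_0$ on $U$ belongs to $\Met(S)$.
\end{remark}

\subsection{Continuation of the anomaly}\label{se:anomaly}

For a Beltrami coefficient $\mu$ on $\sphere$, let $w^\mu$ be the solution of the Beltrami equation fixing $0$, $1$ and $\infty$. It depends holomorphically on $\mu$ \cite{AB}. On an open set where $\mu$ is smooth, $w^\mu$ is a diffeomorphism and depends continuously on $\mu$ in the $C^\infty$ topology \cite{ES}. Hence its derivatives there also depend holomorphically on $\mu$.

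\begin{proposition}\label{pr:anomaly}
For any closed connected surface $\Sigma$, the function $\log\Nor$ extends holomorphically to $\Met(\Sigma)$.
\end{proposition}

\begin{proof}
In each genus we construct a complex metric $g_*$ with the same $\mu$ and $\nu$ as $g$, depending holomorphically on $(\mu,\bar\nu)$. We do not require $g_*$ to agree with $g_0$ on $U$. The formulas below give its conformal factor $e^{2\sigma_*}$, which is nowhere zero, and is positive when $\mu=\nu$. Since the set of pairs $(\mu,\nu)$ is convex, there is a unique continuous choice of $\sigma_*$ which is real when $\mu=\nu$. Then $L(g,g_*)$ is holomorphic in $g$.

Suppose that the genus is at least two, and lift $\mu$ and $\nu$ to the upper half-plane. Let $w$ be the normalized solution whose Beltrami coefficient is $\mu(z)$ on the upper half-plane and $\overline{\nu(\bar z)}$ on the lower half-plane. For $\operatorname{Im}z>0$ put $f(z)=w(z)$ and $\tilde f(z)=w(\bar z)$. Then $df$ and $d\tilde f$ are non-zero multiples of $dz+\mu\,d\bar z$ and $d\bar z+\bar\nu\,dz$, and $f\neq\tilde f$. Set
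\[
 g_*=-\frac{4\,df\,d\tilde f}{(f-\tilde f)^2}.
\]
This is the complex metric of Bers' simultaneous uniformization; compare \cite{BE}. A deck transformation changes $f$ and $\tilde f$ by the same M\"obius transformation, so $g_*$ descends to $\Sigma$. If $\mu=\nu$ then $\tilde f=\bar f$ and $g_*=g_{\rm can}$. So $L(g,g_*)$ is the required extension.

In genus one, write $\Sigma=\C/(\mathbb Z+\tau_0\mathbb Z)$, and put $f=w^\mu$ and $\tilde f=\overline{w^\nu}$. The forms $df$ and $d\tilde f$ have periods $1,\tau$ and $1,\tilde\tau$ respectively, with $\operatorname{Im}\tau>0>\operatorname{Im}\tilde\tau$. Take $g_*=2i\,df\,d\tilde f/(\tau-\tilde\tau)$. Again $g_*=g_{\rm can}$ when $\mu=\nu$.

In genus zero, write $\Sigma=\sphere$, and again put $f=w^\mu$ and $\tilde f=\overline{w^\nu}$. On $\C\setminus\{0\}$ the function $f\tilde f$ has winding number zero, so it has a logarithm vanishing at $1$. Fix a smooth real function $\chi$ on $\sphere$ equal to $1$ near $0$ and to $-1$ near $\infty$, and set
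\[
 \psi=\tfrac12\,\chi\log(f\tilde f),\qquad g_*=e^{2\psi}\,\frac{df\,d\tilde f}{f\tilde f}.
\]
This metric equals $df\,d\tilde f$ near $0$ and $d(1/f)\,d(1/\tilde f)$ near $\infty$. So it is smooth, and $\kappa_{g_*}$ is supported in a fixed compact subset of $\C\setminus\{0\}$.

Suppose that $g$ is real. Put $\psi_1=\chi\log|w|$ and $g_1=e^{2\psi_1}|dw/w|^2$. We have $f_*g_*=e^{2\psi\circ f^{-1}}|dw/w|^2$, and $\psi\circ f^{-1}=\psi_1$ near $0$ and $\infty$. By Green's formula the cross terms in \eqref{eq:Liouville} cancel, and
\[
 24\pi\,L(f_*g_*,g_1)=\int\psi\,\kappa_{g_*}-\int\psi_1\kappa_{g_1}.
\]
Therefore
\[
 \log\Nor(g)=L(g,g_*)+\frac1{24\pi}\int\psi\,\kappa_{g_*}+\text{const}.
\]
The right-hand side is holomorphic on $\Met(\Sigma)$.
\end{proof}

From now on $\Nor(g)^c$ means $\exp(c\log\Nor(g))$, with this extension of the logarithm.

\section{Analytic continuation of the states of a disc}\label{se:discs}

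In this section we continue vectors by continuing their inner products.

\subsection{Positive kernels}

By a \emph{holomorphic kernel} on $\Met=\Met(S)$ we mean a continuous function $K(g,g')$ which is holomorphic in $g$ and antiholomorphic in $g'$. It is \emph{positive} on a subset if the matrix $(K(g_i,g_j))$ is positive semidefinite for every finite collection of points of that subset. The next two lemmas are in the spirit of \cite{Glaser}; we include proofs in the form that we need.

\begin{lemma}\label{le:propagate}
If a holomorphic kernel $K$ is positive on the real metrics, then $K(g,g)\geq0$ for every $g\in\Met$.
\end{lemma}

\begin{proof}
Restrict $K$ to a convex slice $V\subset\C^m$ containing $g$ and the origin, whose real points are $V\cap\R^m$. Call $a\in V$ good if every finite principal submatrix of
\[
 \big(\partial_z^\alpha\partial_{\bar w}^\beta K(a,a)\big)_{\alpha,\beta}
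\]
is positive semidefinite. The good points form a closed set. The derivatives are limits of finite differences in real directions. So $a$ is good whenever $K$ is positive on a neighborhood of $a$ in $a+\R^m$. In particular the origin is good.

If $a$ is good, the Taylor expansion of $K$ at $(a,a)$ shows that $K$ is positive on a polydisc about $a$. Hence every point of that polydisc is good. Since $V$ is connected, all of its points are good. Now take $\alpha=\beta=0$.
\end{proof}

\begin{lemma}\label{le:vector}
Let $K$ be a holomorphic kernel on $\Met$. Let $\Psi$ be a map from the real metrics to a Hilbert space such that $\langle\Psi(g),\Psi(g')\rangle=K(g,g')$. Then $\Psi$ has a unique holomorphic extension to $\Met$, and this identity holds on all of $\Met\times\Met$.
\end{lemma}

\begin{proof}
Let $E$ be the linear span of the vectors $\Psi(g)$ with $g$ real. For $u=\sum a_j\Psi(g_j)\in E$ define
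\[
 F_u(g)=\sum\bar a_jK(g,g_j),\qquad g\in\Met .
\]
For real $g$ this is $\langle\Psi(g),u\rangle$. By the identity principle, $F_u$ depends only on $u$, and it does so antilinearly. By the Cauchy-Schwarz inequality, the holomorphic kernel
\[
 \|u\|^2K(g,g')-F_u(g)\overline{F_u(g')}
\]
is positive on the real metrics. Lemma \ref{le:propagate} gives
\[
 |F_u(g)|^2\leq K(g,g)\,\|u\|^2\qquad\text{for all }g\in\Met .
\]
So there is a unique vector $\Psi(g)$ in the closure of $E$ with $\langle\Psi(g),u\rangle=F_u(g)$ for all $u\in E$, and $\|\Psi(g)\|^2\leq K(g,g)$. For real $g$ this is the original vector.

On each finite-dimensional slice, $\Psi$ is locally bounded, and its inner products with the vectors of $E$ are holomorphic. So $\Psi$ is holomorphic on each slice. Applying the identity principle in each variable gives $\langle\Psi(g),\Psi(g')\rangle=K(g,g')$ everywhere, and this implies that $\Psi$ is continuous. Uniqueness also follows from the identity principle.
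\end{proof}

\subsection{The states of a disc}

\begin{theorem}\label{th:disc}
Let $D$ be a cap which is a disc without decoration. In any reflection positive theory, the map $g\mapsto\Psi(D,g)$ extends to a holomorphic map $\Met(D)\to\Hil$, and
\begin{equation}\label{eq:disc_norm}
 \|\Psi(D,g)\|^2=\widehat Z(S^2)\,\Nor(g\cup\bar g)^c .
\end{equation}
\end{theorem}

\begin{proof}
The surface $D\cup\bar D$ is a sphere. By \eqref{eq:GNS} and \eqref{eq:sphere}, for real $g$ and $g'$ we have
\[
 \langle\Psi(D,g),\Psi(D,g')\rangle=\widehat Z(S^2)\,\Nor(g\cup\bar g')^c .
\]
By Proposition \ref{pr:anomaly} the right-hand side is a holomorphic kernel on $\Met(D)$. Apply Lemma \ref{le:vector}.
\end{proof}

\section{Variation of the complex structure in large discs}\label{se:Teich}

Gardiner-Schiffer variation produces local coordinates on Teichm\"uller space by changing the complex structure inside small discs \cite{Gardiner,Nag}. This is how the charts of \cite{RSS} are built. In Section \ref{se:slices} we show that large discs reach any prescribed compact set. In Section \ref{se:descent} we show that an analytic continuation in the variation parameters descends to Teichm\"uller space.

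\subsection{Schiffer slices}\label{se:slices}

Fix a closed connected decorated surface $\Sigma$ of genus $p$, with decorated points $x_1,\dots,x_n$ and a metric $g_0$. Adding unlabelled points if necessary, we assume that $2p-2+n>0$. Let $T$ be the Teichm\"uller space of $\Sigma\setminus\{x_1,\dots,x_n\}$, and let $d=3p-3+n$. Let $\mathcal M$ be the open unit ball in the space of bounded measurable Beltrami differentials, and let $\Pi:\mathcal M\to T$ be the projection. We use three standard facts. For the first two see \cite{Nag}; the third is due to Douady and Earle \cite{DE}.
\begin{enumerate}
\item[(T1)] The Bers embedding realizes $T$ as a bounded domain of holomorphy in $\C^d$. It is diffeomorphic to $\R^{2d}$, and $\Pi$ is holomorphic.
\item[(T2)] If $\mu_j\to\mu$ almost everywhere and $\sup_j\|\mu_j\|_\infty<1$, then $\Pi(\mu_j)\to\Pi(\mu)$.
\item[(T3)] There is a real analytic map $e:T\to\mathcal M$ such that $\Pi\circ e=\mathrm{id}$.
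\end{enumerate}

\begin{definition}
A \emph{cutting graph} is a finite piecewise smooth graph $\Gamma\subset\Sigma$ which contains $x_1,\dots,x_n$ and whose complement is a disjoint union of open discs, each conformally equivalent to $\disk$. A \emph{Schiffer slice} for $\Gamma$ is a set $V=E\cap\mathcal M$, where $E$ is a finite-dimensional complex vector space of smooth Beltrami differentials with compact support in $\Sigma\setminus\Gamma$.
\end{definition}

A Schiffer slice is convex, and the supports of all its elements lie in one compact subset of $\Sigma\setminus\Gamma$. There is always a cutting graph whose complement is a single disc. Fix a diffeomorphism of $T$ with $\R^{2d}$, and let $B_R\subset T$ be the open ball of radius $R$ about the origin.

\begin{theorem}\label{th:slice}
For every cutting graph $\Gamma$ and every $R>0$, there are a Schiffer slice $V$ and a $C^1$ map $s:B_R\to V$ such that $\Pi\circ s=\mathrm{id}$.
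\end{theorem}

\begin{proof}
Identify each component of $\Sigma\setminus\Gamma$ conformally with $\disk$, so that Beltrami differentials become functions. In each component consider the dyadic squares $Q$ of side $2^{-j}$ whose closures lie in $\disk$. Choose smooth functions $\chi_Q$, supported in the interior of $Q$, with $0\leq\chi_Q\leq1$ and $\iint\chi_Q\geq(1-1/j)|Q|$. Define
\[
 P_j\mu=\sum_Q\chi_Q\cdot\frac1{|Q|}\iint_Q\mu .
\]
The operator $P_j$ is complex linear, has finite rank, and has norm at most one. So it maps $\mathcal M$ into a Schiffer slice $V_j$. Also $P_j\mu\to\mu$ in $L^1$ of each copy of $\disk$, and $\Gamma$ has area zero. Every subsequence therefore has a further subsequence converging almost everywhere. By (T2), $\Pi\circ P_j\to\Pi$ pointwise on $\mathcal M$.

By (T1) the maps $\Pi\circ P_j:\mathcal M\to\C^d$ are holomorphic and uniformly bounded. Vitali's theorem on complex lines shows that their directional derivatives converge pointwise. By Cauchy's estimates their first and second derivatives are uniformly bounded on each ball of radius less than one. So the maps and their directional derivatives converge uniformly on compact sets of points and directions. With $e$ as in (T3), it follows that
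\[
 u_j=\Pi\circ P_j\circ e\longrightarrow\mathrm{id}
\]
in the $C^1$ topology on compact subsets of $T$.

Choose $j$ so that $|u_j-\mathrm{id}|\leq1$ and $\|Du_j-I\|\leq1/2$ on the closure of $B_{R+1}$. Then $u_j$ is a diffeomorphism of $B_{R+1}$ onto its image. For $y\in B_R$, the map $x\mapsto y+x-u_j(x)$ is a contraction of the closed unit ball about $y$, so the image contains $B_R$. Take $V=V_j$ and $s=P_j\circ e\circ u_j^{-1}$.
\end{proof}

\subsection{Descent to Teichm\"uller space}\label{se:descent}

\begin{definition}
Let $\bz$ be a function on a connected complex manifold $M$. A \emph{polarization} of $\bz$ is a holomorphic function $\bZ$ on $M\times\overline M$ such that $\bZ(X,X)=\bz(X)$ for all $X\in M$.
\end{definition}

A polarization is unique if it exists, since the diagonal is a totally real submanifold of maximal dimension.

\begin{proposition}\label{pr:descent}
Let $V$ and $s:B_R\to V$ be as in Theorem \ref{th:slice}, and let $\bz$ be any function on $T$. If $\bz\circ\Pi$ has a polarization $F$ on $V$, then
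\[
 (X,Y)\longmapsto F(s(X),s(Y))
\]
is a polarization of $\bz$ on $B_R$.
\end{proposition}

\begin{proof}
The values on the diagonal are correct, so we only need to prove holomorphicity. Let $\Pi_1,\dots,\Pi_d$ be the components of $\Pi|_V$ in the Bers embedding. Consider
\[
 \Theta(\mu,\nu)=\partial_\mu F(\mu,\nu)\wedge d\Pi_1(\mu)\wedge\dots\wedge d\Pi_d(\mu).
\]
This is a form in the first variable whose coefficients are holomorphic on $V\times\overline V$.

We claim that $\Theta(\mu,\mu)=0$. This is clear if $\Pi|_V$ is not a submersion at $\mu$. Otherwise the fibre of $\Pi|_V$ is a complex submanifold near $\mu$, and the restriction of $F$ to the diagonal is constant on it. The $(1,0)$ part of the differential of this restriction is $\partial_\mu F$. So $\partial_\mu F$ vanishes on the kernel of $d\Pi$, which proves the claim. By uniqueness of polarization, $\Theta$ vanishes identically. The same argument applies to the second variable.

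Since $\Pi\circ s=\mathrm{id}$, the map $\Pi|_V$ is a submersion at each point of $s(B_R)$. Let $X_0,Y_0\in B_R$. We have shown that near $(s(X_0),s(Y_0))$ the function $F$ is constant along the fibres of $\Pi\times\Pi$. So in a neighborhood of this point $F(\mu,\nu)=F_0(\Pi(\mu),\Pi(\nu))$, with $F_0$ holomorphic in its first and antiholomorphic in its second variable. As $s$ is continuous, $F(s(X),s(Y))=F_0(X,Y)$ near $(X_0,Y_0)$.
\end{proof}

\section{Correlation functions are holomorphic on quasi-Fuchsian space}\label{se:main}

We prove the main theorem in Section \ref{se:proof_main}, and derive its consequences for closed surfaces in Section \ref{se:consequences}.

\subsection{The main theorem}\label{se:proof_main}

We keep the notation of Section \ref{se:Teich}. The tangent lines at the $i$th puncture form a holomorphic line bundle over $T$. By (T1) it has a nowhere vanishing holomorphic section $\tau_i$. Given a reflection positive theory, define
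\[
 \bz(X)=\widehat Z\big(X;\tau_1(X),\dots,\tau_n(X)\big),\qquad X\in T .
\]
Thus $\bz$ is the correlation function in the metric of constant curvature. Another choice of the $\tau_i$ multiplies $\bz$ by a holomorphic and an antiholomorphic factor.

Let $v_i$ be the given tangent vector at a labelled point $x_i$, with weights $h_i,\tilde h_i$. If $\mu$ vanishes on a fixed disc about $x_i$, we can write $v_i=\lambda_i(\mu)\tau_i(\Pi(\mu))$. The function $\lambda_i$ is holomorphic and nowhere zero on a convex set, so it has a holomorphic logarithm. Set
\[
 \Lambda(\mu,\nu)=\exp\sum_i\Big(h_i\log\lambda_i(\mu)+\tilde h_i\,\overline{\log\lambda_i(\nu)}\Big),
\]
where the sum is over the labelled points. By axioms (1)--(3), a real metric $g=(\sigma,\mu,\bar\mu)$ satisfies
\begin{equation}\label{eq:real_formula}
 Z(\Sigma,g)=\Nor(g)^c\,\Lambda(\mu,\mu)\,\bz(\Pi(\mu)).
\end{equation}

\begin{theorem}\label{th:main}
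In any reflection positive theory, and for any genus and any labels, the correlation function $\bz$ is real analytic on $T$ and extends uniquely to a holomorphic function $\bZ$ on $T\times\overline T$.

Moreover, for each compact set $C\subset T$ there are a constant $A$ and a decorated Riemann surface $\Sigma_C$ of genus $2p$ with $2n$ points, both independent of the theory, such that
\begin{equation}\label{eq:bound}
 |\bZ(X,Y)|^2\leq e^{A(|c|+\sum_i(|h_i|+|\tilde h_i|))}\;\widehat Z(S^2)\,\widehat Z(\Sigma_C)
 \qquad\text{for }X,Y\in C .
\end{equation}
\end{theorem}

\begin{proof}
Choose a cutting graph $\Gamma$ whose complement is one disc, and a conformal map $\zeta:\Sigma\setminus\Gamma\to\disk$. Fix $R>0$, and let $V$ and $s$ be given by Theorem \ref{th:slice}. Choose $r<1$ so that the supports of the elements of $V$ lie in $\{|\zeta|<r\}$. Change $g_0$ within its conformal class so that it equals $|d\zeta/\zeta|^2$ near the circle $|\zeta|=r$. This affects neither $\bz$ nor the Beltrami differentials.

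Now $D=\{|\zeta|\leq r\}$ is a cap without decoration. Let $S$ be the mirror image of the closure of $\Sigma\setminus D$. It is also a cap, and $\Sigma=D\cup\bar S$. For $\mu,\nu\in V$ let $g_{\mu,\nu}$ be the complex metric $(0,\mu,\bar\nu)$. It agrees with $g_0$ on $\bar S$ and on a fixed collar of $\partial D$. Using Theorem \ref{th:disc}, define
\begin{equation}\label{eq:F}
 F(\mu,\nu)=\Lambda(\mu,\nu)^{-1}\,\Nor(g_{\mu,\nu})^{-c}\,\big\langle\Psi(D,g_{\mu,\nu}),\Psi(S)\big\rangle .
\end{equation}
This function is holomorphic on $V\times\overline V$, by Theorem \ref{th:disc} and Proposition \ref{pr:anomaly}. By \eqref{eq:GNS} and \eqref{eq:real_formula} we have $F(\mu,\mu)=\bz(\Pi(\mu))$. So Proposition \ref{pr:descent} provides a polarization of $\bz$ on $B_R$. By uniqueness, the polarizations for different values of $R$ agree where both are defined. Together they give $\bZ$ on $T\times\overline T$.

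To prove \eqref{eq:bound}, take $R$ with $C\subset B_R$ and put $\Sigma_C=S\cup\bar S$. Then $\|\Psi(S)\|^2$ equals $\widehat Z(\Sigma_C)$ times the $c$th power of a fixed positive number. Apply the Cauchy-Schwarz inequality and \eqref{eq:disc_norm} to \eqref{eq:F}. The functions $\log\lambda_i$, $\log\Nor(g_{\mu,\nu})$ and the logarithm of the anomaly in \eqref{eq:disc_norm} do not depend on the theory, and they are bounded for $\mu,\nu$ in the compact set $s(C)$.
\end{proof}

\begin{remark}
Let $\Sigma^B$ be a bordered surface. Sewing punctured discs to its boundary curves gives a holomorphic map from $T(\Sigma^B)$ to $T$, together with tangent vectors at the punctures which vary holomorphically \cite{RS}. Since $T(\Sigma^B)$ is simply connected, the corresponding functions $\lambda_i$ have holomorphic logarithms. So correlation functions of rigged surfaces have polarizations on $T(\Sigma^B)$. They then have polarizations on the Hilbert manifold $T_0(\Sigma^B)$ of \cite{RSS}, whose inclusion in $T(\Sigma^B)$ is holomorphic.
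\end{remark}

\subsection{Consequences for closed surfaces}\label{se:consequences}

\begin{corollary}\label{co:closed}
For every closed connected decorated surface $\Sigma$, the function $g\mapsto Z(\Sigma,g)$ extends holomorphically to $\Met(\Sigma)$.
\end{corollary}

\begin{proof}
By \eqref{eq:real_formula}, the extension is $\Nor(g)^c\Lambda(\mu,\nu)\bZ(\Pi(\mu),\Pi(\nu))$.
\end{proof}

Next we recover the picture of Friedan and Shenker. Let $p\geq2$ and $n=0$. Let $\Omega(X)$ be the period matrix, and let $\det'\Delta$ be the regularized determinant of the hyperbolic Laplacian. Set
\[
 J=\frac{\det'\Delta}{\det\operatorname{Im}\Omega}.
\]
Multiplication by $J^{c/2}$ converts the normalization by the hyperbolic metric into the normalization by the Hodge line bundle. Suppose that a mapping class $m$ acts on period matrices by $\Omega\mapsto(a\Omega+b)(a'\Omega+b')^{-1}$. Put $j_m=\det(a'\Omega+b')$, and choose a branch of $j_m^{c/2}$ on $T$.

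\begin{corollary}\label{co:FS}
For any reflection positive theory there are vector spaces $W$ and $\widetilde W$ with a non-degenerate bilinear pairing, projective representations $\varrho$ and $\tilde\varrho$ of the mapping class group which preserve the pairing, and maps $\Phi:T\to W$ and $\widetilde\Phi:T\to\widetilde W$ with the following properties.
\begin{enumerate}
\item The pairing of $\Phi$ with any vector of $\widetilde W$ is holomorphic, and the pairing of $\widetilde\Phi$ with any vector of $W$ is antiholomorphic.
\item $\Phi(mX)=j_m(X)^{c/2}\varrho(m)\Phi(X)$ and $\widetilde\Phi(mX)=\overline{j_m(X)^{c/2}}\,\tilde\varrho(m)\widetilde\Phi(X)$.
\item $J(X)^{c/2}\,\bz(X)=\big(\Phi(X),\widetilde\Phi(X)\big)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By a theorem of Kim \cite{Kim}, the function $\log\det'\Delta$ has a polarization on $T$. So does $\log\det\operatorname{Im}\Omega$, because $(\Omega(X)-\overline{\Omega(Y)})/2i$ has positive definite real part. By Theorem \ref{th:main}, the function $J^{c/2}\bz$ therefore has a polarization $G$. We have $\bz(mX)=\bz(X)$ and $J(mX)=|j_m(X)|^2J(X)$. By uniqueness of polarization,
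\begin{equation}\label{eq:modular}
 G(mX,mY)=j_m(X)^{c/2}\,\overline{j_m(Y)^{c/2}}\,G(X,Y).
\end{equation}
Put $\Phi(X)=G(X,\cdot)$ and $\widetilde\Phi(Y)=G(\cdot,Y)$. Let $W$ and $\widetilde W$ be the spaces of functions which these span, and define $(\Phi(X),\widetilde\Phi(Y))=G(X,Y)$. Pairing with $\widetilde\Phi(Y)$ is evaluation at $Y$, and pairing with $\Phi(X)$ is evaluation at $X$. So the pairing is well defined and non-degenerate, and (1) and (3) hold. Define
\[
 (\varrho(m)u)(mY)=\overline{j_m(Y)^{c/2}}\,u(Y),\qquad
 (\tilde\varrho(m)\tilde u)(mX)=j_m(X)^{c/2}\,\tilde u(X).
\]
These are projective actions by the cocycle identity for $j_m$. Equation \eqref{eq:modular} gives (2), and also the invariance of the pairing.
\end{proof}

Thus $W$ defines a projectively flat bundle over moduli space, and $\Phi$ is a holomorphic section of its twist by the power $c/2$ of the Hodge bundle. We do not assert that $W$ has finite dimension or an invariant positive inner product.

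We turn to Lorentzian signature. Let $C_n$ be the space of $n$-tuples of distinct points of $\C$, and let $\widetilde C_n$ be its universal cover. Given labels, the $n$-point function on the plane is $\widehat Z(\sphere;z_1,\dots,z_n)$, with the tangent vector $\partial/\partial x$ at each point.

\begin{corollary}\label{co:Lorentz}
For every $n\geq2$, the $n$-point function extends holomorphically to $\widetilde C_n\times\overline{\widetilde C_n}$. The corresponding Wightman functions on the Minkowski plane and on the Lorentzian cylinder are real analytic at every configuration in which no two points are null separated.
\end{corollary}

\begin{proof}
Add an unlabelled point at $\infty$. There is a holomorphic map from $\widetilde C_n$ to the Teichm\"uller space of the sphere with $n+1$ punctures. The ratios of the vectors $\partial/\partial x$ to the $\tau_i$ are holomorphic and non-zero on $\widetilde C_n$, so they have holomorphic logarithms. By Theorem \ref{th:main} the $n$-point function has a polarization $G(z,w)$ on $\widetilde C_n$.

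The convex set $P=\{\operatorname{Im}z_1>\dots>\operatorname{Im}z_n\}$ lies in $C_n$, and we fix a lift of it to $\widetilde C_n$. The Wightman function is by definition the boundary value of $G$ on $P\times P$, with
\[
 z_k=x_k-t_k+i\epsilon_k,\qquad w_k=x_k+t_k+i\epsilon_k,\qquad \epsilon_1>\dots>\epsilon_n,\quad\epsilon_k\to0 .
\]
If no two points are null separated, the limits of $z$ and $w$ belong to $C_n$. A small ball about either limit meets $P$ in a convex set, so the lift of $P$ extends across that limit. Hence the boundary value is real analytic there. For the cylinder, apply the same argument after the substitution $z_k\mapsto e^{iz_k}$, $w_k\mapsto e^{iw_k}$. The conformal factors which this introduces are entire.
\end{proof}

Finally, the estimate \eqref{eq:bound} shows that pointwise control of partition functions gives control on all of quasi-Fuchsian space.

\begin{corollary}
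Let $Z_k$ be reflection positive theories without labels and with bounded central charges. Suppose that $\sup_k|\widehat Z_k(X)|<\infty$ for each closed Riemann surface $X$. Then a subsequence converges to a reflection positive theory, and in every genus the functions $\bZ_k$ converge locally uniformly on $T\times\overline T$ along it.
\end{corollary}

\begin{proof}
Apply \eqref{eq:bound}, Montel's theorem and a diagonal argument, arranging also that the central charges converge. The conditions of Definition \ref{de:RP} pass to the limit.
\end{proof}

\section{Bordered surfaces and expansions in a channel}\label{se:bordered}

Throughout this section we fix a unitary Segal theory. In Section \ref{se:amplitudes} we continue its amplitudes, and in Section \ref{se:waves} we continue the individual terms of its conformal block expansions.

\subsection{Amplitudes for complex metrics}\label{se:amplitudes}

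\begin{theorem}\label{th:bordered}
For every connected admissible surface $S$, the amplitude $g\mapsto\Amp(S,g)$ extends uniquely to a holomorphic map
\[
 \Met(S)\longrightarrow\Hil^{\otimes b_+}\otimes\overline{\Hil}^{\otimes b_-}.
\]
The extension has the following properties.
\begin{enumerate}
\item The sewing axiom, the identity $\Amp(\bar S,\bar g)=\overline{\Amp(S,g)}$ and the Weyl transformation law hold for all complex metrics.
\item Let $\varphi$ and $\tilde\varphi$ be any two diffeomorphisms which are isotopic to the identity through maps fixing $U$ pointwise. Replacing $\mu$ by $\varphi^*\mu$ and $\nu$ by $\tilde\varphi^*\nu$ multiplies $\Amp(S,g)$ by a non-zero scalar.
\end{enumerate}
\end{theorem}

\begin{proof}
If $S$ is closed, the existence of the extension is Corollary \ref{co:closed}. Otherwise the double $S\cup\bar S$ is closed and connected, and for real $g,g'$ the axioms give
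\[
 \langle\Amp(S,g),\Amp(S,g')\rangle=Z(S\cup\bar S,\,g\cup\bar g').
\]
By Corollary \ref{co:closed} the right-hand side is a holomorphic kernel on $\Met(S)$. Lemma \ref{le:vector} gives the extension. Contraction of two tensors is a continuous bilinear operation, so (1) follows from the identity principle.

To prove (2), identify tangent vectors to $\Met(S)$ with symmetric tensors. Let $\xi$ be a vector field and $\phi$ a function, both vanishing on $U$, and let $\mathcal L_\xi$ be the Lie derivative. If $g$, $\xi$ and $\phi$ are real, then differentiating the first two axioms gives
\begin{equation}\label{eq:Ward}
 d\Amp_g\big(\mathcal L_\xi g+2\phi g\big)=\Big(\frac c{12\pi}\int\phi\,\kappa_g\Big)\Amp(S,g).
\end{equation}
Both sides are holomorphic in $g$ and complex linear in $(\xi,\phi)$. So \eqref{eq:Ward} holds for all complex $g$, $\xi$ and $\phi$.

Choose smooth isotopies $\varphi_t$ and $\tilde\varphi_t$, and let $g_t$ be the complex metric with first component $\sigma$ and Beltrami differentials $\varphi_t^*\mu$ and $\tilde\varphi_t^*\nu$. Locally $g_t$ is a multiple of $df_t\,d\tilde f_t$. Here $f_t=f\circ\varphi_t$ and $\tilde f_t=\tilde f\circ\tilde\varphi_t$, where $f$ is a conformal coordinate for $\mu$ and $\tilde f$ is the conjugate of one for $\nu$. The forms $df_t$ and $d\tilde f_t$ are a basis of the complexified cotangent space. So there is a unique complex vector field $\xi_t$ such that
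\[
 df_t(\xi_t)=\partial_tf_t,\qquad d\tilde f_t(\xi_t)=\partial_t\tilde f_t .
\]
It is independent of the choice of $f$ and $\tilde f$, and it vanishes on $U$. The tensor $\partial_tg_t-\mathcal L_{\xi_t}g_t$ is then of the form $2\phi_tg_t$, with $\phi_t$ vanishing on $U$. By \eqref{eq:Ward}, the derivative of $\Amp(S,g_t)$ is a continuous scalar function of $t$ times $\Amp(S,g_t)$. This proves (2).
\end{proof}

By Remark \ref{re:allowable}, the theorem covers all allowable metrics which agree with $g_0$ on $U$. Part (2) says that, up to a scalar, the amplitude is attached to a pair of rigged surfaces, one for each chirality.

\subsection{Convergence of the expansion in a channel}\label{se:waves}

Let $\Hil=\bigoplus_a\Hil_a$ be a countable orthogonal decomposition. Assume that each projection $P_a$ commutes with the amplitude of every undecorated annulus with one incoming and one outgoing curve. The main example is the decomposition into irreducible modules for the two Virasoro algebras.

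Let $\Sigma$ and $T$ be as in Section \ref{se:Teich}. Fix disjoint oriented simple closed curves $\gamma_1,\dots,\gamma_l$ which avoid the decorated points, and let $\mathbf a=(a_1,\dots,a_l)$. Given $X\in T$, represent the curves by disjoint analytically parametrized curves on $X$. Choose a conformal metric in which $\gamma_i$ is the core of a short flat cylinder, and let $Q_i$ be the amplitude of this cylinder. Compute $\bz(X)$ by cutting out the cylinders and contracting, and then replace each $Q_i$ by $P_{a_i}Q_i$. We call the resulting number $\bz_{\mathbf a}(X)$ a \emph{partial wave}. In the main example, when the curves form a pants decomposition, the partial waves are the terms of the conformal block expansion in that channel.

\begin{lemma}\label{le:waves}
The partial wave $\bz_{\mathbf a}(X)$ depends only on $X$ and on the isotopy class of the system of curves. Furthermore $\sum_a\|P_aQ_i\|_{\rm HS}<\infty$.
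\end{lemma}

\begin{proof}
The normalization by $\Nor^{-c}$ removes the dependence on the metric. Suppose that $\gamma_i$ is replaced by a disjoint parallel curve, such that the annulus between them contains no other curve and no decorated point. The value does not change, since $P_{a_i}$ commutes with the amplitude of the annulus. Any two isotopic systems are joined by finitely many such moves. Indeed, one can subdivide the isotopy so finely that consecutive positions of each curve are both disjoint from a common parallel analytic curve. The same commutation shows that the lengths of the cylinders are irrelevant.

Cutting the cylinder in half shows that $Q_i=Q^*Q$ for a Hilbert-Schmidt operator $Q$. So $Q_i$ is positive and of trace class. Since it commutes with $P_a$, we have $\sum_a\|P_aQ_i\|_{\rm HS}\leq\sum_a\operatorname{tr}(P_aQ_i)=\operatorname{tr}Q_i$.
\end{proof}

\begin{theorem}\label{th:waves}
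Each partial wave $\bz_{\mathbf a}$ extends to a holomorphic function $\bZ_{\mathbf a}$ on $T\times\overline T$, and
\[
 \bZ=\sum_{\mathbf a}\bZ_{\mathbf a},\qquad\text{with}\qquad
 \sum_{\mathbf a}\,\sup_{C\times C}|\bZ_{\mathbf a}|<\infty
\]
for every compact set $C\subset T$. In particular, the expansions in any two channels converge absolutely to the same function on all of $T\times\overline T$.
\end{theorem}

\begin{proof}
Represent the $\gamma_i$ by analytic curves on $(\Sigma,g_0)$, and choose a cutting graph $\Gamma$ which contains them. Let $R$ be such that $C\subset B_R$, and let $V$ and $s$ be given by Theorem \ref{th:slice}. As in the proof of Theorem \ref{th:main}, choose closed discs $D_1,\dots,D_k$, one in each component of $\Sigma\setminus\Gamma$, whose interiors contain the supports of the elements of $V$. Change $g_0$ conformally so that these discs are caps, and so that each $\gamma_i$ is the core of a short flat cylinder disjoint from them.

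The complement of the discs has an amplitude $\Xi\in\overline\Hil^{\otimes k}$. Let $\Xi_{\mathbf a}$ be the vector obtained from it by replacing each $Q_i$ by $P_{a_i}Q_i$. The norm of a contraction of two tensors is at most the product of their norms. So by Lemma \ref{le:waves},
\[
 \sum_{\mathbf a}\|\Xi_{\mathbf a}\|<\infty,\qquad \sum_{\mathbf a}\Xi_{\mathbf a}=\Xi .
\]
Regard $\Xi_{\mathbf a}$ as a linear functional on $\Hil^{\otimes k}$. For $\mu,\nu\in V$ define
\[
 F_{\mathbf a}(\mu,\nu)=\Lambda(\mu,\nu)^{-1}\Nor(g_{\mu,\nu})^{-c}\;
 \Xi_{\mathbf a}\big(\Amp(D_1,g_{\mu,\nu})\otimes\dots\otimes\Amp(D_k,g_{\mu,\nu})\big).
\]
By Theorem \ref{th:disc} this is holomorphic on $V\times\overline V$. Since $\mu$ vanishes on the cylinders, the same curves can be used to compute the partial wave at $\Pi(\mu)$. Hence $F_{\mathbf a}(\mu,\mu)=\bz_{\mathbf a}(\Pi(\mu))$ by Lemma \ref{le:waves}.

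Proposition \ref{pr:descent} now gives a polarization of $\bz_{\mathbf a}$ on $B_R$. As $R$ is arbitrary, we obtain $\bZ_{\mathbf a}$ on $T\times\overline T$. On the compact set $s(C)\times s(C)$, the function $F_{\mathbf a}$ is bounded by $\|\Xi_{\mathbf a}\|$ times a constant independent of $\mathbf a$. This proves the absolute convergence. The sum is holomorphic and equals $\bz$ on the diagonal, so it is $\bZ$.
\end{proof}

\end{document}
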